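\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm U}\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}\newcommand{\fB}{\mathfrak B}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\sA}{\mathsf A}\newcommand{\sD}{\mathsf D}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
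\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Theta lifts and modular symbols in compact quotients]
{Theta lifts and modular symbols in compact quotients of $\SL_N(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\geq5$. We compute the cohomology in degree $N-1$ of every compact congruence quotient of $\SL_N(\R)/\SO(N)$. This is the lowest degree in which there can be classes other than invariant forms. These classes are theta lifts of holomorphic forms of weight $N$ on totally indefinite quaternion algebras, and a Brauer class attached to the lattice determines which algebras occur. The modular symbols of codimension $N-1$ span exactly the summand belonging to the matrix algebra. We deduce a Hodge type theorem for levels with at most one non-split prime, its failure in general, and an exact formula for Betti numbers.
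\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The work of Kudla--Millson and Branchereau}
Kudla and Millson \cite{KM} showed that special cycles on orthogonal and unitary locally symmetric spaces are the Fourier coefficients of a modular form with values in cohomology. Bergeron, Millson and M{\oe}glin \cite{BMM1,BMM2} used this to prove \emph{Hodge type theorems}, which describe the span of the special cycles in low degree.

Branchereau \cite{Br} developed the corresponding theta lift for
\[
S=\SL_N(\R)/\SO(N).
\]
The special cycles are now images of the symmetric space of $\GL_{N-1}(\R)$. They have codimension $N-1$ and are modular symbols in the sense of Ash and Borel \cite{AB}. For subgroups of $\SL_N(\Z)$ their generating series is modular of weight $N$. Following Mazur, Branchereau asks how much of the homology these cycles account for \cite[\S1.4]{Br}.

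We answer this question for all compact congruence quotients of $S$ when $N\geq5$. We also determine the whole cohomology in degree $N-1$, including for the quotients that contain no special cycle. Non-compact quotients and torsion classes are not treated here.

\subsection{Cocompact lattices in $\SL_N(\R)$}\label{sec:lattices}
Throughout, $N\geq5$. By Margulis' arithmeticity theorem, a cocompact lattice in $\SL_N(\R)$ is commensurable with an arithmetic subgroup of a group $G^1$ of one of two types.
\begin{itemize}
\item \emph{Inner type.} $G^1=\SL_1(D)$, where $D$ is a central division algebra of degree $N$ over $F=\Q$ that splits over $\R$.
\item \emph{Outer type.} $G^1=\SU(V)$. Here $F$ is totally real, with real places $v_0,\dots,v_{d-1}$, and $E/F$ is a quadratic extension that is split at $v_0$ and complex at the other $v_i$. The algebra $D$ is a central division algebra over $E$, split above $v_0$, with an involution of the second kind. Finally $V$ is an anisotropic Hermitian space over $D$ of degree $N$, positive definite at $v_1,\dots,v_{d-1}$.
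\end{itemize}
We write $r$ for the degree of $D$. The \emph{degree} of a vector space over $D$ is $r$ times its dimension.

For a congruence subgroup $\Gamma\subset G^1(F)$ let $S_\Gamma=\Gamma\backslash S$, and let $\overline\Gamma$ be the closure of $\Gamma$ in $G^1(\A_f)$, where $\A$ denotes the adeles of $F$. The space
\[
\cH=\varinjlim_\Gamma H^{N-1}(S_\Gamma;\C)
\]
is a representation of $G^1(\A_f)$, and $H^{N-1}(S_\Gamma;\C)=\cH^{\overline\Gamma}$. It contains the space $\cI$ of $\SL_N(\R)$-invariant forms of degree $N-1$. The dimension of $\cI$ is the number of partitions of $N-1$ into distinct parts taken from $5,9,13,\dots$. In degrees below $N-1$ every class is invariant \cite{BW}.

\subsection{The cohomology in degree $N-1$}
For $G^1$ of outer type, let $\fB$ be the set of isomorphism classes of totally indefinite quaternion algebras $B$ over $F$ such that
\[
[B\otimes_FE]=[D]\quad\text{in the Brauer group of }E.
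\]
This set is infinite if $r\leq2$ and empty otherwise. It contains $M_2(F)$ exactly when $r=1$. For the inner type we put $\fB=\emptyset$.

The main involution of $B\in\fB$ and the conjugation of $E$ define a unitary group $\U_B\subset(B\otimes E)^\times$, whose derived group is the norm one group of $B$. Let $\cA_N(B)$ be the representation generated by the holomorphic cusp forms of parallel weight $N$ on $\U_B$; its archimedean component is specified in \S\ref{sec:HB}. We fix an orthogonal decomposition of it into irreducible representations $\sigma$, and denote by $\theta(\sigma_f)$ the product of their local theta lifts at the finite places.

\begin{thm}\label{thm:A}
For every $G^1$ as in \S\ref{sec:lattices}, the theta lift gives a decomposition of $G^1(\A_f)$-modules
\[
\cH=\cI\oplus\bigoplus_{B\in\fB}\cH_B,\qquad
\cH_B\simeq\bigoplus_{\sigma\subset\cA_N(B)}\theta(\sigma_f).
\]
Each $\cH_B$ is infinite-dimensional and defined over $\Q$.
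\end{thm}

\begin{cor}\label{cor:index}
If $r\leq2$, then $b_{N-1}(S_\Gamma)$ is unbounded as $\Gamma$ runs over the congruence subgroups. If $r\geq3$, then $H^{N-1}(S_\Gamma;\C)=\cI$ for all of them.
\end{cor}

\begin{rmk}
The bound $N\geq5$ is the natural one. For $N=4$ the Speh representation also has cohomology in degree $3$, and for $N=3$ the degree $2$ is in the tempered range.
\end{rmk}

\subsection{The span of the special cycles}
Special cycles exist only when $G^1$ is of outer type and $r=1$ (Remark \ref{rmk:nocycles}). In that case $V$ is a Hermitian space over $E$, and each $x\in V$ of totally positive length defines a compact cycle $Z_x$ of codimension $N-1$ in $S_\Gamma$. Their generating series is a Hilbert cusp form of parallel weight $N$ (Proposition \ref{prop:series}). Let $\cZ(\Gamma)\subset H^{N-1}(S_\Gamma;\C)$ be the span of their Poincar\'e duals.

\begin{thm}\label{thm:B}
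Suppose that $r=1$. For every congruence subgroup $\Gamma$ we have
\[
\cZ(\Gamma)=(\cH_{M_2(F)})^{\overline\Gamma}.
\]
\end{thm}

The division algebras in $\fB$ are therefore the only obstruction to a Hodge type theorem. Let $L\subset V$ be an $\cO_E$-lattice that is maximal among those on which $Q(x)=(x,x)$ is integral. For a non-zero ideal $\fn\subset\cO_F$, let $\Gamma(\fn)$ be the group of $\gamma\in G^1(F)$ with $(\gamma-1)L\subset\fn L$.

\begin{cor}\label{cor:hodge}
Suppose that $r=1$.
\begin{enumerate}
\item If at most one prime factor of $\fn$ is non-split in $E$, then
\[
H^{N-1}(S_{\Gamma(\fn)};\C)=\cI\oplus\cZ(\Gamma(\fn)).
\]
In particular this holds whenever $\fn$ is a prime power.
\item The codimension of $\cI\oplus\cZ(\Gamma)$ in $H^{N-1}(S_\Gamma;\C)$ is unbounded as $\Gamma$ runs over all congruence subgroups.
\end{enumerate}
\end{cor}

\subsection{The unramified case}
Suppose that $r=1$, that $N$ is even, that $E/F$ is unramified at all finite places, and that $L$ is self-dual. An example is $L=\cO_E^N$ with $E$ generated by Lehmer's number. Let $\cS_N(\fn)$ be the space of holomorphic cusp forms of parallel weight $N$ and principal level $\fn$ on $\U_{M_2(F)}=\U(1,1)$, as defined in \S\ref{sec:unr}.

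\begin{thm}\label{thm:C}
If all prime factors of $\fn$ split in $E$, then
\[
b_{N-1}(S_{\Gamma(\fn)})=\dim\cI+\lvert\mathrm{Gr}_{2,N}(\cO_F/\fn)\rvert\cdot\dim\cS_N(\fn),
\]
where $\mathrm{Gr}_{2,N}$ is the Grassmannian of planes in $N$-space.
\end{thm}

\subsection{Earlier work and method}
Non-zero geometric classes in compact quotients of $S$ were constructed by Schimpf \cite{Sc} and, for the cycles considered here, by Wang \cite{Wan}. To construct the spaces $\cH_B$ we use Li's method of theta lifting in the convergent range \cite{Li2}. The plan for showing that there are no other classes is that of \cite{BMM1,BMM2}: base change gives a pole of an $L$-function, and the pole gives a theta lift. For ball quotients, the analogue of Corollary \ref{cor:hodge}(2) appears in \cite{BMM2}, and vanishing theorems of the kind in Corollary \ref{cor:index} are due to Clozel \cite{Cl}.

Two steps differ from \cite{BMM1,BMM2}, and they are what allows $D$ to be arbitrary. First, we use no Arthur packets. The pole comes from weak base change and a trivial zero forced by the real place, in the spirit of Luo--Rudnick--Sarnak \cite{LRS}. Second, for $r\geq2$ we use no regularized Siegel--Weil formula. We replace it by a Fourier--Jacobi argument, modelled on the treatment of minimal representations in \cite{GRS} and applied to the enlarged doubling construction of M{\oe}glin \cite{Moe}.

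\begin{rmk}
Weak base change is a theorem of Shin \cite{Shin}, recalled as Theorem \ref{thm:shin}. It is stated there under the hypothesis of the twisted weighted fundamental lemma, which is proved in the recent preprint \cite{HD}. The construction of the $\cH_B$, Theorem \ref{thm:B} and Corollary \ref{cor:hodge}(2) do not depend on it.
\end{rmk}

\section{Locally symmetric spaces and special cycles}

We write $[H]=H(F)\backslash H(\A)$, and use $\times$ for normalized parabolic induction on general linear groups. A product of irreducible unitary representations is irreducible \cite{Vo,Se}.

\subsection{Cohomological representations}
Let $\sD_N$ be the discrete series of $\GL_2(\R)$ of weight $N$ that is trivial on $\R_{>0}$, and put
\[
\sA=\sD_N\times\one_{N-2}.
\]
Its Langlands parameter is the sum of one irreducible two-dimensional representation and the characters
\begin{equation}\label{eq:param}
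\lvert\cdot\rvert^j,\qquad j=-\tfrac{N-3}2,\ -\tfrac{N-5}2,\ \dots,\ \tfrac{N-3}2.
\end{equation}
It is self-dual and has the infinitesimal character of the trivial representation. It is not isomorphic to its twist by $\mathrm{sgn}\circ\det$, so it stays irreducible on $\SL_N(\R)$.

\begin{lem}\label{lem:VZ}
The only non-trivial irreducible unitary representation of $\SL_N(\R)$ with $(\mathfrak g,K)$-cohomology in degree $N-1$ is $\sA$, and this cohomology is one-dimensional.
\end{lem}

\begin{proof}
By \cite{VZ}, such a representation is a module $A_{\mathfrak q}$ with Levi subgroup $S(\prod_j\GL_{m_j}(\C)\times\GL_{N-2m}(\R))$, where $1\leq m=\sum m_j\leq N/2$. Its cohomology starts, with dimension one, in degree
\[
\tfrac12\Bigl(m(2N-2m+1)-\sum m_j^2\Bigr)\ \geq\ N-1+\tfrac12(m-1)(2N-3m-2).
\]
Since $N\geq5$, we have $2N-3m-2>0$. Hence $m=1$, and then $\mathfrak q$ is unique up to conjugation by $\SO(N)$. The corresponding module is $\sA$ by \cite{Sp}.
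\end{proof}

We extend $\sA$ trivially to the compact factors at $v_1,\dots,v_{d-1}$. Matsushima's formula and strong approximation give
\begin{equation}\label{eq:mats}
\cH=\cI\oplus\varinjlim_\Gamma\Hom_{G^1(F_\infty)}\bigl(\sA,L^2([G^1])^{\overline\Gamma}\bigr).
\end{equation}

\begin{prop}\label{prop:inner}
If $G^1$ is of inner type, then $\cH=\cI$.
\end{prop}

\begin{proof}
Otherwise a twist of $\sA$ is the real component of an automorphic representation of $D^\times$. By \cite{Ba} it is also the real component of a discrete automorphic representation of $\GL_N(\A)$. The latter is a Speh representation built from $b$ shifted copies of one cuspidal representation. Since the parameter of $\sA$ has exactly one two-dimensional summand, $b=1$. This is impossible because $\sA$ is not generic.
\end{proof}

From now on $G^1$ is of outer type.

\subsection{The unitary group and its centre}
Let $G=\U(V)$, so that $G(F_{v_0})=\GL_N(\R)$. Its centre is the norm one torus $\U(1)$ of $E/F$. The reduced norm identifies $G(F)G^1(\A)\backslash G(\A)$ with $[\U(1)]$. A \emph{twist} of an automorphic representation of $G$ will mean its product with a character $\lambda$ of this compact group. Fourier expansion gives, for smooth functions and probability measures,
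\begin{equation}\label{eq:restrict}
\int_{[G^1]}f\,\overline{f'}=\sum_\lambda\int_{[G]}f\,\overline{f'\lambda}.
\end{equation}

The units in $\U(1)(F)$ have rank one. Choose embeddings $\iota_i\colon E\to\C$ above the $v_i$, and such a unit $\varepsilon$ with $\iota_0(\varepsilon)>1$. Part (1) of the next lemma is Salem's observation \cite{Sa} on the conjugates of a Salem number.

\begin{lem}\label{lem:centre}
Let $\pi$ be an irreducible automorphic representation of $G$ such that $\pi_\infty$ contains $\sA$ on restriction to $G^1(F_\infty)$.
\begin{enumerate}
\item If $\pi_{v_0}=\sA$, then $\pi_{v_i}$ is trivial for all $i\geq1$, so that $\pi_\infty=\sA$.
\item Some twist of $\pi$ has archimedean component $\sA$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\pi_\infty=\sA\otimes(\kappa\circ\Nrd)$ for a character $\kappa$ of $\U(1)(F_\infty)$. The central character of $\pi$ is automorphic, so $\kappa(\varepsilon^m)=1$ for some $m\geq1$. By Chevalley's theorem $\varepsilon^{m\Z}$ contains a congruence subgroup. Hence $\kappa$ extends to $[\U(1)]$, which proves (2).

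In (1), write $\kappa_{v_i}(z)=z^{k_i}$, so that $\prod_{i\geq1}\iota_i(\varepsilon)^{mk_i}=1$. Apply an automorphism of $\C$ carrying $\iota_j$ to $\iota_0$. It carries the other $\iota_i$ to complex embeddings, under which $\varepsilon$ has absolute value one. Taking absolute values gives $k_j=0$.
\end{proof}

\subsection{Special cycles}\label{sec:cycles}
Suppose that $r=1$. Then $V_{v_0}=\R^N\oplus\R^N$, with $Q(x',x'')=x'^{\,t}x''$ and $g(x',x'')=(gx',g^{-t}x'')$, as in \cite{Br}. Let $X$ be the space of positive definite symmetric matrices, so that $X\simeq S\times\R_{>0}$. For $x\in V$ with $Q(x)$ totally positive, put
\[
X_x=\{z\in X: zx''=x'\},\qquad S_x=\{z\in S: zx''\in\R_{>0}\,x'\}.
\]
The projection to $S$ maps $X_x$ diffeomorphically onto $S_x$, which is co-oriented by $\R^N/\R x'$. Let $\Gamma_x$ be the group of $\gamma\in\Gamma$ with $\gamma x'\in\R_{>0}\,x'$. It is an arithmetic subgroup of the anisotropic stabilizer of the line $Ex$, and it preserves the co-orientation. The special cycle $Z_x$ is the image of the compact space $\Gamma_x\backslash S_x$ in $S_\Gamma$.

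Pullback and transfer preserve the spans of special cycles. Hence $\cZ=\varinjlim\cZ(\Gamma)$ satisfies $\cZ(\Gamma)=\cZ\cap\cH^{\overline\Gamma}$.

\begin{lem}\label{lem:orth}
The space $\cZ$ is orthogonal to $\cI$ for the inner product of harmonic forms.
\end{lem}

\begin{proof}
It suffices to show that each $\alpha\in\cI$ vanishes on the normal spaces of $S_x$. By homogeneity we may take $x=(e_1,e_1)$ and $z=1$. The normal space has the basis $e_1e_j^t+e_je_1^t$, $j\geq2$, and $\mathrm{diag}(1,\dots,1,-1)$ reverses its orientation. But $\alpha$ is a polynomial in the forms $\mathrm{tr}\,(z^{-1}dz)^{4k+1}$, so it is invariant under all of $\mathrm O(N)$.
\end{proof}

\begin{rmk}\label{rmk:nocycles}
For general $r$, suppose that a subgroup of $\Gamma$ acts cocompactly on a translate of $S_{(e_1,e_1)}$. By Borel density, the $E$-subalgebra that it generates in $\mathrm{End}_D(V)$ becomes $\R\times M_{N-1}(\R)$ under $\iota_0$. The two factors have different dimensions, so both are defined over $E$. This gives an idempotent of reduced rank one, and forces $r=1$. The same argument excludes the inner type.
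\end{rmk}

\section{Theta lift}

\subsection{Weil representation}\label{sec:weil}
A \emph{plane} is a non-degenerate skew-Hermitian space $W$ over $D$ of degree $2$. Planes exist only if $r\leq2$, which we assume in this section. We have $\U(W)=\U_B$ for a quaternion algebra $B$ with $[B\otimes E]=[D]$. At a place $v$ that is non-split in $E$, the algebra $D$ splits and $W_v$ is an ordinary skew-Hermitian plane, isotropic exactly when $B_v$ is split. We call $W$ \emph{indefinite} if it has signature $(1,1)$ at $v_1,\dots,v_{d-1}$. By Landherr's Hasse principle, $W\mapsto B$ is a bijection from the isometry classes of indefinite planes onto $\fB$.

Fix an additive character and a unitary Hecke character $\mu$ of $E$ extending the quadratic character of $E/F$. They define a Weil representation of the unitary group of the $E$-space $V\otimes_DW$. We pull it back to $G\times\U(W)$ and multiply it by $\mu^{-1}\circ\Nrd$ on $G$. If $N$ is even, we also multiply by $\mu^{-N/2}\circ\Nrd$ on $\U(W)$. Call the result $\omega=\omega_{V,W}$, and let $\theta(g,h;\Phi)$ be its theta kernel.

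At a place $v$ split in $E$, both groups are general linear groups over $F_v$ or over a quaternion algebra. They act on Schwartz functions on a space of rectangular matrices by
\begin{equation}\label{eq:linear}
\omega(g,h)\Phi(x)=\nu_v(h)\,\lvert\Nrd\, g\rvert^{-1}\lvert\Nrd\, h\rvert^{N/2}\,\Phi(g^{-1}xh).
\end{equation}
Here $\nu_v$ is a unitary character, trivial if $N$ is even. When $r=1$ and $W$ is split, $\omega$ is realized on $\cS(V(\A))$. There $G$ acts linearly, and $\SU(W)=\SL_2$ acts by the Weil representation of $(V,Q)$.

We will also use the mixed model. Let $v$ be a finite place, and let $V'=Y\oplus V_0\oplus Y^*$ be a Hermitian space over $E_v$, with $Y$ and $Y^*$ totally isotropic and dual to each other. Let $N_Y$ be the unipotent radical of the stabilizer of $Y$, and $U_Y\subset N_Y$ the abelian subgroup acting trivially on $Y^\perp$. The characters $\beta$ of $U_Y$ correspond to skew-Hermitian forms on $Y$. We have $\omega_{V',W}=\cS(\Hom(Y,W))\otimes\omega_{V_0,W}$, and $U_Y$ acts at the point $x$ by the form $\beta_x$ pulled back from $W$. The twisted Jacquet modules are therefore
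\begin{equation}\label{eq:mixed}
(\omega_{V',W})_{U_Y,\beta}=\cS(\{x:\beta_x=\beta\})\otimes\omega_{V_0,W}.
\end{equation}

\subsection{Local lifts}
Let $\sigma_v$ be an irreducible unitary representation of $\U(W_v)$. Since $N\geq5$, the integral
\begin{equation}\label{eq:form}
(\Phi\otimes\bar\xi,\Phi'\otimes\bar\xi')=\int_{\U(W_v)}\langle\omega(h)\Phi,\Phi'\rangle\,\overline{\langle\sigma_v(h)\xi,\xi'\rangle}\,dh
\end{equation}
converges absolutely. Let $\theta(\sigma_v)$ be the quotient of $\omega_v\otimes\bar\sigma_v$ by the radical of this form.

\begin{lem}\label{lem:local}\leavevmode
\begin{enumerate}
\item If $v$ splits in $E$, then $\theta(\sigma_v)$ is the irreducible representation $\nu_v\bar\sigma_v\times\one$.
\item If $v$ is finite and non-split, then $\theta(\sigma_v)$ is non-zero and irreducible. Let $Y\subset V_v$ be totally isotropic of dimension $2$. There are non-degenerate $\beta$ with $\theta(\sigma_v)_{U_Y,\beta}\neq0$, and all of them are isometric to $W_v$.
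\item If $v=v_i$ with $i\geq1$, then $\theta(\sigma_v)$ is zero or irreducible. It is the trivial representation if and only if $W_v$ has signature $(1,1)$ and $\sigma_v$ is the discrete series $\cD_v$ of lowest weight $N$ generated by the Gaussian in $\cS(V_v)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x_0$ be the matrix whose top block is the identity and whose other entries vanish. By \eqref{eq:linear}, the convergent integral
\begin{equation}\label{eq:T}
T(\Phi\otimes\bar\xi)(g)=\int_{\U(W_v)}(\omega(g,h)\Phi)(x_0)\,\overline{\sigma_v(h)\xi}\,dh
\end{equation}
defines an intertwining map to $\nu_v\bar\sigma_v\times\one$. It is non-zero when $\Phi\geq0$ is concentrated near $x_0$. Write the matrices of maximal rank as $k^{-1}x_0h$, with $k$ in a maximal compact subgroup. This turns \eqref{eq:form} into a positive multiple of $\langle T(\Phi\otimes\bar\xi),T(\Phi'\otimes\bar\xi')\rangle$.

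(2) The Witt index of $V_v$ is at least $2$, so the pair is in the stable range and irreducibility is proved in \cite{Li1}. The restriction on $\beta$ follows from \eqref{eq:mixed}. For existence, take $\Phi=\one_\Omega\otimes\Phi_0$, with $\Omega$ a small neighbourhood of an isomorphism $Y\to W_v$. Only elements $h$ close to $1$ contribute to \eqref{eq:form}, so $\Phi\otimes\bar\xi$ has non-zero image. Under $U_Y$, this image involves only non-degenerate characters.

(3) Since $G(F_v)$ is compact, $\omega_v$ is a direct sum of tensor products of irreducible representations of the two groups, and each factor determines the other. The factors for $\U(W_v)$ are integrable. By the orthogonality relations, $\theta(\sigma_v)$ is the partner of $\sigma_v$ in this sum, or zero if there is none. If $W_v$ is definite, then $G(F_v)$ acts on $\mathrm{Sym}(\C^N\otimes\C^2)\otimes\det$ or its dual, and there are no invariants. In signature $(1,1)$ the invariants are the radial functions on $V_v$, which form $\cD_v$.
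\end{proof}

\subsection{Global lifts}
For a cusp form $f$ on $\U(W)$, put
\[
\theta(\Phi,f)(g)=\int_{[\U(W)]}\theta(g,h;\Phi)\,\overline{f(h)}\,dh.
\]
Let $\Theta(\sigma)$ be the span of these functions for $f$ in an irreducible cuspidal representation $\sigma$.

\begin{prop}\label{prop:rallis}\leavevmode
\begin{enumerate}
\item We have $\Theta(\sigma)\simeq\bigotimes_v\theta(\sigma_v)$, and orthogonal representations $\sigma$ have orthogonal lifts.
\item Each function $\theta(\cdot,h;\Phi)$ lies in the closed span of the constants and the $\Theta(\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W^-$ be $W$ with the opposite form. For the pair $(G,\U(W\oplus W^-))$, the convergence condition in Weil's Siegel formula \cite[Th\'eor\`eme 5]{We} is $N>4$. The integral of the theta kernel over $[G]$ is then an absolutely convergent Siegel Eisenstein series. Unfolding it as in \cite{Li2} gives Rallis' formula
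\[
\langle\theta(\Phi,f),\theta(\Phi',f')\rangle=\int_{\U(W)(\A)}\langle\omega(h)\Phi,\Phi'\rangle\,\overline{\langle hf,f'\rangle}\,dh.
\]
The right side is the absolutely convergent product of the forms \eqref{eq:form}. This proves (1).

Let $f_0$ be an automorphic form on $G$ orthogonal to the constants. Then $h\mapsto\langle\theta(\cdot,h;\Phi),f_0\rangle$ is cuspidal. Indeed there is nothing to check for anisotropic $W$, and for split $W$ only $x=0$ contributes to the constant term, because $V$ is anisotropic. If $f_0$ is also orthogonal to every $\Theta(\sigma)$, this function is orthogonal to all cusp forms and so vanishes. This proves (2).
\end{proof}

\subsection{The spaces $\cH_B$}\label{sec:HB}
For an indefinite plane $W$ with algebra $B$, put
\[
\cD=\nu_{v_0}\sD_N\otimes\bigotimes_{i\geq1}\cD_{v_i}.
\]
We define $\cA_N(B)$ as the $\cD$-isotypic space of cusp forms on $\U(W)$. If $\sigma\subset\cA_N(B)$, then $\Theta(\sigma)\simeq\sA\otimes\theta(\sigma_f)$ is non-zero, by Lemma \ref{lem:local} and Proposition \ref{prop:rallis}. There is a converse.

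\begin{lem}\label{lem:rigid}
Let $W$ be any plane and $\sigma$ a cuspidal representation of $\U(W)$. Suppose that $\Theta(\sigma)$ is non-zero and contains $\sA$ on restriction to $G^1(F_\infty)$. Then $W$ is indefinite and $\sigma_\infty=\cD$.
\end{lem}

\begin{proof}
The representation $\nu_{v_0}\bar\sigma_{v_0}\times\one_{N-2}$ is $\sA\otimes(\kappa\circ\det)$ for some $\kappa$. Its parameter contains the characters \eqref{eq:param}, so $\kappa=1$ and $\nu_{v_0}\bar\sigma_{v_0}=\sD_N$. Now apply Lemma \ref{lem:centre}(1) and Lemma \ref{lem:local}(3).
\end{proof}

\begin{prop}\label{prop:embed}
The spaces $\Theta(\sigma)$, for $B\in\fB$ and $\sigma\subset\cA_N(B)$, are mutually orthogonal, and restriction to $[G^1]$ is an isometry on their sum. Moreover $\cA_N(B)\neq0$ for every $B\in\fB$.
\end{prop}

\begin{proof}
Two different indefinite planes differ at a finite non-split place, so their lifts are not isomorphic by Lemma \ref{lem:local}(2). With Proposition \ref{prop:rallis}, this gives orthogonality.

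By \eqref{eq:restrict}, the isometry follows if $\Theta(\sigma)\simeq\Theta(\sigma')\otimes\lambda$ forces $\lambda=1$. At almost all split places, the Satake parameters of $\sigma_v$ and $\sigma_v'$ have absolute value at most $q_v^{1/2}$. The unique largest parameter of both $\theta(\sigma_v)$ and $\theta(\sigma'_v)$ is therefore $q_v^{(N-3)/2}$, and $\lambda_v=1$. The Hecke character $z\mapsto\lambda(z/\bar z)$ of $E$ is thus trivial at a set of primes of density one, so $\lambda=1$.

The centres of $G$ and $\U(W)$ act on $\omega$ by the same operators, up to an automorphic character. Hence the central character of $\cD$ is trivial on a power of $\varepsilon$. As $\cD$ is integrable modulo the centre, the Poincar\'e series of its matrix coefficients are non-zero cusp forms at deep enough level.
\end{proof}

By \eqref{eq:mats}, the restrictions define independent subspaces
\[
\cH_B\simeq\bigoplus_{\sigma\subset\cA_N(B)}\theta(\sigma_f)
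\]
of $\cH$. They are orthogonal to $\cI$, and infinite-dimensional by Lemma \ref{lem:local}(1).

\section{Poles of Eisenstein series}

In this section $r$ is arbitrary. We call a place $v$ of $F$ \emph{good} if it is finite, splits in $E$ as $w\bar w$, and $D$ splits at $w$.

\subsection{Siegel Eisenstein series}
Let $H$ be the unitary group of a split Hermitian space over $D$ of degree $2n$, with $n>2$. Let $P$ be the stabilizer of a Lagrangian, and $U$ its unipotent radical. For a unitary Hecke character $\eta$ of $E$, let $I(s,\eta)$ be the normalized induction from $P$ of $(\eta\lvert\cdot\rvert_E^s)\circ\Nrd$. The Eisenstein series $\mathcal E(h,\Psi_s)$ of a smooth holomorphic section $\Psi_s$ is meromorphic in $s$ \cite{La}. A \emph{polar form} at $s_0$ is a coefficient of a negative power of $s-s_0$ in such a series. Right translates of polar forms are polar forms.

For a finite set $\Sigma$ of places, put
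\[
\Delta_n^\Sigma(s)=\prod_{j=1}^nL^\Sigma\bigl(2s+j,\ \eta|_{\A^\times}\,\epsilon_{E/F}^{\,n-j}\bigr).
\]
This is holomorphic and non-zero for $\mathrm{Re}\,s>0$. The next lemma uses arguments of Howe \cite{Ho} and Kudla--Rallis \cite{KR}.

\begin{lem}\label{lem:polar}
Let $R$ be a polar form at a real point $s_0>0$, and let $v$ be a good place. Let $\mathcal R$ be the module that $R$ generates under $H(F_v)=\GL_{2n}(F_v)$.
\begin{enumerate}
\item If $\eta_w\eta_{\bar w}\neq1$, then $R=0$.
\item If $\eta_w\eta_{\bar w}=1$ and $s_0=(n-2)/2$, then every irreducible subquotient of $\mathcal R$ is $J=\one_2\times\one_{2n-2}$ up to a character.
\end{enumerate}
\end{lem}

\begin{proof}
A non-degenerate Fourier coefficient of $\mathcal E$ along $U$ is $\Delta^\Sigma_n(s)^{-1}$ times finitely many local Jacquet integrals. These integrals are entire \cite{Ka,Wal}. Hence all non-degenerate Fourier coefficients of $R$ vanish.

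Let $\alpha\in C_c^\infty(U(F_v))$ have Fourier transform supported on non-degenerate characters. The Fourier expansion shows that $\alpha*R$ vanishes on $H(\A^v)$, hence everywhere by weak approximation. The same holds for the translates of $R$. So no subquotient of $\mathcal R$ has a non-degenerate twisted Jacquet module along $U$.

Filtering by the order of the pole, we see that the irreducible subquotients of $\mathcal R$ are subquotients of
\[
I_v(s_0,\eta)=(\eta_w\lvert\cdot\rvert^{s_0})\circ\det\ \times\ (\eta_{\bar w}^{-1}\lvert\cdot\rvert^{-s_0})\circ\det.
\]
This module does have non-degenerate twisted Jacquet modules, coming from the big cell. By Zelevinsky's theory of segments \cite{Ze}, it is irreducible in case (1), so $R=0$.

In case (2) it has length two. The two segments overlap in $[-\frac12,\frac12]$, so one factor is $J$ up to a character. By \eqref{eq:T}, $J$ is a quotient of the Weil representation of $\GL_{2n}\times\GL_2$. By \eqref{eq:mixed} it has no non-degenerate twisted Jacquet module along $U$. The other factor therefore has one, and cannot occur in $\mathcal R$.
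\end{proof}

\subsection{A pole of the standard $L$-function}
The following is the only result that we need from the stable trace formula.

\begin{thm}[Shin \cite{Shin}]\label{thm:shin}
Let $\pi$ be an irreducible automorphic representation of $G$. There are unitary cuspidal representations $\Pi_i$ of $\GL_{n_i}(\A_E)$ and integers $b_i\geq1$ with $\sum n_ib_i=N$ such that
\[
\Pi=\mathop{\boxplus}_i\Bigl(\Pi_i\lvert\cdot\rvert^{\frac{b_i-1}2}\boxplus\Pi_i\lvert\cdot\rvert^{\frac{b_i-3}2}\boxplus\dots\boxplus\Pi_i\lvert\cdot\rvert^{\frac{1-b_i}2}\Bigr)
\]
is the base change of $\pi$ at almost all places. Its infinitesimal character is the base change of that of $\pi_\infty$.
\end{thm}

We write $L^\Sigma(s,\pi\times\eta)=L^\Sigma(s,\Pi\otimes\eta)$, and call the pairs $(\Pi_i,b_i)$ the \emph{blocks} of $\Pi$. Until the end of \S\ref{sec:FJ}, we fix an irreducible $\pi\subset L^2([G])$ with $\pi_\infty=\sA$.

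\begin{lem}\label{lem:zero}
Let $\eta$ be a Hecke character of finite order, trivial at infinity, with $\eta_w\eta_{\bar w}\neq1$ at some good place. Then $L^\Sigma(\frac{N-3}2,\pi\times\eta)=0$ for all large $\Sigma$.
\end{lem}

\begin{proof}
We use the doubling method \cite{PSR} on $H=\U(V\oplus V^-)$, where $P$ stabilizes the diagonal. Since $V$ is anisotropic, every rational Lagrangian is the graph of an element of $G(F)$. For factorizable $f,f'\in\pi$, unfolding and the unramified computation \cite[Theorem 3.1]{Li2} give
\[
\int_{[G\times G]}\mathcal E((g,g'),\Psi_s)f(g)\overline{f'(g')}\,\eta^{-1}(\Nrd\, g')
=\frac{L^\Sigma(s+\frac12,\pi\times\eta)}{\Delta_N^\Sigma(s)}\prod_{v\in\Sigma}\zeta_v(s),
\]
where $\zeta_v(s)=\int_{G(F_v)}\Psi_{v,s}((g,1))\langle gf_v,f_v'\rangle\,dg$. By Lemma \ref{lem:polar}(1), the left side is holomorphic at $s_0=(N-4)/2>0$.

For $v\neq v_0$, a section supported in the open orbit $G(F_v)$ makes $\zeta_v$ a non-zero constant. At $v_0$ the flag variety is the Grassmannian of $N$-planes in $\R^{2N}$. Take the section given on the chart of graphs by a function $\Phi\in C_c^\infty(M_N(\R))$. Then
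\[
\zeta_{v_0}(s)=\int_{\GL_N(\R)}\Phi(g)\langle gf_{v_0},f'_{v_0}\rangle\lvert\det g\rvert^{s+N/2}\,dg
\]
is a Godement--Jacquet integral for $\sA$ at the point $s+\frac12$. By \eqref{eq:param}, the factor $L(s+\frac12,\sA)$ has a pole at $s_0$. So the integral has a pole at $s_0$ for some matrix coefficient and some Schwartz function \cite{Ja}. Its Laurent coefficients are tempered distributions, so we can take $\Phi$ compactly supported. The partial $L$-function must cancel this pole.
\end{proof}

\begin{prop}\label{prop:pole}
One block of $\Pi$ is $(\chi,N-2)$, where $\chi$ is a conjugate self-dual character. Consequently $L^\Sigma(s,\pi\times\chi^{-1})$ has a pole at $s=(N-1)/2$, and its Euler product converges absolutely to the right of this point.
\end{prop}

\begin{proof}
The infinitesimal character of $\Pi$ at a real place has entries in $\frac{N-1}2+\Z$. Hence
\begin{equation}\label{eq:parity}
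n_i=1\quad\Longrightarrow\quad b_i\equiv N\pmod 2.
\end{equation}
Suppose that all $b_i\leq N-3$. Fix a good place $v$ and a quadratic character $\eta_0$ that is trivial at infinity, ramified at $w$ and unramified at $\bar w$. Lemma \ref{lem:zero} applies to $\eta=\eta_0\eta_1$ whenever $\eta_1$ has finite order, is trivial at infinity and is unramified above $v$.

At $s=(N-3)/2$, the factors of $L^\Sigma(s,\pi\times\eta)$ are values $L^\Sigma(t,\Pi_i\otimes\eta)$ with $t\geq(N-2-b_i)/2$. None vanishes when $t\geq1$, by Jacquet and Shalika \cite{JS}. The only other possibility is $t=1/2$ and $b_i=N-3$. By \eqref{eq:parity} this requires $n_i=2$ and $N\leq6$, and there is at most one such block. Rohrlich's theorem \cite{Ro} says that a cuspidal $L$-function of $\GL_2$ is non-zero at a given point after twisting by a suitable ray class character, which may be taken unramified at any given finite set of places. We can thus choose $\eta_1$ so that this factor is non-zero too. This contradicts Lemma \ref{lem:zero}.

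Hence some $b_i\geq N-2$. Then $n_i=1$, and $b_i$ is $N-2$ or $N$ by \eqref{eq:parity}. If $b_i=N$, then $\pi_v$ is a character at almost all good places, and so $\pi$ is a character by strong approximation. Thus $b_i=N-2$. This block is the only one of its length, and $\Pi$ is conjugate self-dual, so $\chi=\Pi_i$ is conjugate self-dual. The pole comes from the factor $\zeta_E^\Sigma(s-\frac{N-3}2)$, since all other factors converge absolutely at $s=(N-1)/2$.
\end{proof}

\subsection{From the pole to theta functions}\label{sec:FJ}

\begin{prop}\label{prop:theta}
We have $r\leq2$. Moreover, there is a plane $W$ such that some twist of $\pi$ is not orthogonal to all the functions $\theta(\cdot,1;\Phi)$, $\Phi\in\omega_{V,W}$.
\end{prop}

\begin{proof}
Put $\eta=\chi^{-1}$.

\emph{The case $r=1$.} Here $F\neq\Q$, since $V$ is anisotropic. At a complex place, the infinitesimal character shows that $\chi(z)=(z/\bar z)^a$ with $a\in\Z$. So $\chi|_{\A^\times}$ is not $\epsilon_{E/F}$, and is therefore trivial. For such a character the following criterion holds \cite[\S3]{JW}: if $L^\Sigma(s,\pi\times\eta)$ has a pole at $s=\frac{N+1}2-j>0$, then a twist of $\pi$ has a non-zero theta lift to a unitary group in an even number of variables, at most $2j$. We apply it with $j=1$. The number of variables is not zero, because $\pi$ is not a character.

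From now on let $r\geq2$.

\emph{Step 1: a residue on a group of rank one.} Let $V'=Y\oplus V\oplus Y^*$, where $Y$ is a line over $D$. The group $G'=\U(V')$ has $F$-rank one, with minimal parabolic $P'=(D^\times\times G)N'$. We take
\[
H=\U(V'\oplus V^-),\qquad n=N+r,\qquad s_0=(n-2)/2.
\]
A rational Lagrangian meets $V'$ in an isotropic line $Y'$, and is the graph of an isometry $Y'^\perp/Y'\to V$. So $G'(F)$ acts transitively on them, with stabilizer $D^\times N'(F)$. For $f\in\pi$, unfolding gives
\begin{equation}\label{eq:pullback}
\int_{[G]}\mathcal E((g',g),\Psi_s)f(g)\eta^{-1}(\Nrd\, g)\,dg=\sum_{\gamma\in P'(F)\backslash G'(F)}\Psi'_s(\gamma g').
\end{equation}
Here
\[
\Psi'_s(g')=\int_{G(\A)}\Psi_s((g',g))f(g)\eta^{-1}(\Nrd\, g)\,dg
\]
is a section of the representation of $G'$ induced from $\eta\lvert\cdot\rvert^s\otimes\pi$. The constant term of \eqref{eq:pullback} is $\Psi_s'+M(s)\Psi_s'$, where $M(s)$ is the intertwining operator.

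Outside a large set $\Sigma$ the algebra $D$ splits, and the unramified computations of \cite[\S2]{JW} apply. The section $\Psi'_s$ is the spherical section times $L^\Sigma(s+\frac{r+1}2,\pi\times\eta)/\Delta_N^\Sigma(s+\frac r2)$, which is finite and non-zero at $s_0$. The operator $M(s)$ contributes
\[
\frac{L^\Sigma(s-\frac{r-1}2,\pi\times\eta)}{L^\Sigma(s+\frac{r+1}2,\pi\times\eta)}\,c(s),
\]
where $c(s)$ is a quotient of Hecke $L$-functions whose arguments at $s_0$ are at least $N-1$. Since $s_0-\frac{r-1}2=\frac{N-1}2$, this has a pole at $s_0$ by Proposition \ref{prop:pole}.

For $v\in\Sigma$, the flag variety of $H$ contains the open set $G(F_v)\,\mathsf w\,N'(F_v)$, where $\mathsf w$ is the Weyl element of $G'$. Let $\Psi_{v,s}$ be given on this set by a compactly supported function $\alpha_1(g^{-1})\alpha_2(u)$, independent of $s$. Then
\[
(M_v(s)\Psi'_{v,s})(1)=\Bigl(\int\alpha_2\Bigr)\pi_v(\alpha_1)f_v,
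\]
which we can make non-zero.

Hence there is a polar form $R$ at $s_0$ such that
\[
R'(g')=\int_{[G]}R((g',g))f(g)\eta^{-1}(\Nrd\, g)\,dg
\]
has a constant term whose restriction to $G(\A)$ is a non-zero vector of $\pi$. In particular $R'$ is not left invariant under $\SU(V')(\A)$. By strong approximation, $U_Y(\A)$ and $\SU(V')(F)$ generate a dense subgroup of that group. So $R'$ has a non-zero Fourier coefficient along $U_Y$ for some $\beta\neq0$. That is, for some $g'$,
\begin{equation}\label{eq:coefficient}
\int_{[G]}R_\beta((g',g))f(g)\eta^{-1}(\Nrd\, g)\,dg\neq0.
\end{equation}

\emph{Step 2: the bound on $r$.} Fix a good place $v$. As $D$ is a division algebra, $\beta$ is a non-degenerate form on $Y$, so it has rank $r$ at $v$. By \eqref{eq:coefficient} and Lemma \ref{lem:polar}(2), we have $J_{U_Y,\beta}\neq0$. By \eqref{eq:mixed}, $\beta$ has rank at most $2$. Hence $r=2$, and $W=(Y,\beta)$ is a plane.

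\emph{Step 3: the Fourier--Jacobi coefficient.} Let $V_0=V\oplus V^-$, and let $N_Y\subset H$ be the unipotent radical of the stabilizer of $Y$. Modulo the kernel of $\beta$, it is the Heisenberg group of $V_0\otimes_DW$. Let $\vartheta(uh;\Phi)$ denote the theta functions on $N_Y(\A)\rtimes\SU(V_0)(\A)$. The $\beta$-isotypic part of $L^2([N_Y])$ is the irreducible Heisenberg representation, and its smooth vectors are the theta functions. So each polar form $R$ at $s_0$ determines a Schwartz function $\Phi_R$ with $R_\beta(u)=\vartheta(u;\Phi_R)$ on $N_Y(\A)$.

For any $\Phi$, consider the function
\begin{equation}\label{eq:FJ}
h\longmapsto\int_{[N_Y]}R(uh)\,\overline{\vartheta(uh;\Phi)}\,du=\langle\Phi_{hR},\omega(h)\Phi\rangle
\end{equation}
on $[\SU(V_0)]$. At $v$, it depends only on the image of $R\otimes\bar\Phi_v$ under the exact functor
\[
\mathcal R\longmapsto(\mathcal R\otimes\bar\omega_{V_0,W})_{N_Y(F_v)}.
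\]
In \eqref{eq:mixed}, the set $\{x:\beta_x=\beta\}$ is one free orbit of $\U(W_v)$. This functor therefore sends the Weil representation of $H(F_v)\times\U(W_v)$ to $C_c^\infty(\U(W_v))$, with $\SU(V_0)(F_v)$ acting trivially. It follows that this group acts trivially on the image of $J$. By Lemma \ref{lem:polar}(2) it acts trivially on the image of $\mathcal R$, because it is generated by compact subgroups.

So \eqref{eq:FJ} is right invariant under $\SU(V_0)(F_v)$, and hence constant by strong approximation. This means that $\Phi_{hR}=\omega(h)\Phi_R$, and so
\[
R_\beta(h)=\vartheta(h;\Phi_R)\qquad\text{for all }h\in\SU(V_0)(\A).
\]
Apply this to the right translates of the form $R$ in \eqref{eq:coefficient}, with $h=(1,g)$ and $g\in G^1(\A)$. We find $\Phi$ and $f_1\in\pi$ with
\[
\int_{[G^1]}\vartheta((1,g);\Phi)f_1(g)\,dg\neq0.
\]
By continuity we may take $\Phi$ to be a pure tensor for $V_0=V\oplus V^-$. Then $\vartheta((1,g);\Phi)$ is the complex conjugate of a function $\theta(g,1;\Phi')$ with $\Phi'\in\omega_{V,W}$. We conclude by \eqref{eq:restrict}.
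\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
The inner type is Proposition \ref{prop:inner}. For the outer type, let $\mathcal T\subset L^2([G])$ be the closed span of all twists of the $\Theta(\sigma)$, for $B\in\fB$ and $\sigma\subset\cA_N(B)$.

Suppose that $\cH$ is larger than $\cI\oplus\bigoplus\cH_B$. By \eqref{eq:mats}, some copy of $\sA$ in $L^2([G^1])$ is orthogonal to the restrictions of all automorphic forms in $\mathcal T$. The restrictions of automorphic forms on $G$ are dense in $L^2([G^1])$. So this copy pairs non-trivially with an irreducible $\pi\subset\mathcal T^\perp$. By Lemma \ref{lem:centre}(2), we may assume that $\pi_\infty=\sA$.

By Propositions \ref{prop:theta} and \ref{prop:rallis}(2), a twist of $\pi$ is not orthogonal to $\Theta(\sigma)$, for some plane $W$ and some cuspidal $\sigma$. The two are then isomorphic, and Lemma \ref{lem:rigid} gives $\Theta(\sigma)\subset\mathcal T$. This is a contradiction.

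It remains to prove rationality. By Lemma \ref{lem:local}(2), the summand that contains an irreducible constituent of $\bigoplus\cH_B$ is determined by the isometry classes of the non-degenerate $\beta$ occurring in it at the finite non-split places. An automorphism of $\C$ replaces each local $\beta$ by a scalar multiple, and a $p$-adic skew-Hermitian plane is isometric to its multiples. So $\cH_B$ is stable under $\mathrm{Aut}(\C)$, and is defined over $\Q$. This proves Theorem \ref{thm:A}, and Corollary \ref{cor:index} follows.\qed

\section{Span of special cycles}

In this section $r=1$. Except in \S\ref{sec:maximal}, $W$ is the split plane.

\subsection{The generating series}
Let $\varphi\in\Omega^N(X)\otimes\cS(V_{v_0})$ be the closed invariant form of \cite[\S3.3]{Br}. It is the restriction to $X$ of the Kudla--Millson form, and it has weight $N$ under $\SO(2)$. The form $\varphi^0(z,x)=e^{2\pi Q(x)}\varphi(z,x)$ is the pullback of a Gaussian Thom form by a section that is linear in $x$. This section vanishes transversally along $X_x$ if $Q(x)>0$, and nowhere if $Q(x)<0$.

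Let $\Gamma$ be neat and let $\phi\in\cS(V(\A_f))$ be fixed by $\overline\Gamma$. Replace $\varepsilon$ by a power that fixes $\phi$, and put $\widetilde\Gamma=\Gamma\times\varepsilon^\Z$. Then $\widetilde\Gamma\backslash X$ is the product of $S_\Gamma$ with a circle. For $\tau\in\mathbb H^d$, write $y=\mathrm{Im}\,\tau_0$ and $q^a=\exp(2\pi i\sum_j\iota_j(a)\tau_j)$. We define $E_\phi(\tau)$ as the integral along the circle of the closed form
\[
\sum_{x\in V}\phi(x)\,\varphi^0(z,\sqrt y\,x)\,q^{Q(x)}.
\]
For totally positive $a\in F$, let $Z_a(\phi)$ be the sum, over the $\widetilde\Gamma$-orbits of vectors with $Q(x)=a$, of $\phi(x)$ times the image of $\widetilde\Gamma_x\backslash X_x$ in $S_\Gamma$. Here $\widetilde\Gamma_x$ is the stabilizer of $x$. Each such image is a positive multiple of $Z_x$.

\begin{prop}\label{prop:series}
With a suitable orientation of the circle,
\[
[E_\phi(\tau)]=\sum_{a\gg0}[Z_a(\phi)]\,q^a.
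\]
This is a Hilbert cusp form of parallel weight $N$ with values in $H^{N-1}(S_\Gamma;\C)$. As $\Gamma$, $\phi$ and $\tau$ vary, the classes $[E_\phi(\tau)]$ span $\cZ$.
\end{prop}

\begin{proof}
The first two assertions are proved as in \cite{KM,Br}. For $x\neq0$, the sum of $\varphi^0(z,\sqrt y\,\cdot)$ over the orbit $\widetilde\Gamma x$ has a class independent of $y$, by the transgression formula \cite[\S3.5]{Br}. As $y\to\infty$, this sum tends to the current of integration over $\widetilde\Gamma_x\backslash X_x$ if $Q(x)$ is positive at $v_0$, and to zero otherwise. There are no isotropic vectors, and the term $x=0$ has no component along the circle \cite[\S3.4]{Br}. Modularity is that of the theta kernel. The form is cuspidal because its constant term vanishes for every $\phi$.

For the last assertion, fix $x$ with $Q(x)=a\gg0$. The orbit $\overline\Gamma x$ is compact and open in the closed set $\{Q=a\}\subset V(\A_f)$. Choose $\phi$ whose restriction to that set is the indicator function of $\overline\Gamma x$. By Witt's theorem and strong approximation for $\SU(x^\perp)$, the rational vectors in $\overline\Gamma x$ form the single orbit $\Gamma x$. Hence $Z_a(\phi)$ is a positive multiple of $Z_x$.
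\end{proof}

\subsection{The archimedean integral}
Let $\fp$ be the space of complex symmetric matrices of trace zero. Let
\[
\psi\in\Hom_{\SO(N)}\bigl(\wedge^{N-1}\fp,\ \cS(V_{v_0})\bigr)
\]
be the contraction of $\varphi$ with the identity matrix.

\begin{lem}\label{lem:arch}
For $\sigma_{v_0}=\nu_{v_0}\sD_N$, there is a vector $\xi$ such that $T(\psi\otimes\bar\xi)$ is a non-zero map $\wedge^{N-1}\fp\to\sA$.
\end{lem}

\begin{proof}
The partial Fourier transform takes us to the model \eqref{eq:linear} on real $N\times2$ matrices $(x_1,x_2)$. Put $\zeta=x_2-ix_1\in\C^N$. By the computation in \cite[\S4.2]{Br}, we have in this model, up to a non-zero constant,
\[
\psi(Y_1\wedge\dots\wedge Y_{N-1})=\det(\zeta,Y_1\zeta,\dots,Y_{N-1}\zeta)\,e^{-\pi\lVert\zeta\rVert^2}.
\]
Let $u=e_1+ie_2$. Take $Y_1=uu^t$, and $Y_j=ue_{j+1}^t+e_{j+1}u^t$ for $j\geq2$. The determinant becomes
\[
(u^t\zeta)^{N-1}\det(\zeta,u,e_3,\dots,e_N)=i(u^t\zeta)^N.
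\]
At the matrix $x_0h$, with $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, we have $u^t\zeta=b+c+i(d-a)$.

The function equal to $\lvert\det h\rvert^{N/2}(b+c+i(d-a))^{-N}$ for $\det h<0$, and to zero for $\det h>0$, is a matrix coefficient of $\sD_N$ between vectors of weights $N$ and $-N$. With this coefficient, \eqref{eq:T} at $g=1$ gives a non-zero multiple of
\[
\int_{\det h<0}\lvert\det h\rvert^Ne^{-\pi\,\mathrm{tr}(h^th)}\,dh>0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
We must show that $\cZ=\cH_{M_2(F)}$. Let $\psi_\phi$ be the tensor product of $\psi$, the Gaussians at $v_1,\dots,v_{d-1}$, and $\phi$. For $h\in\U(W)(\A)$, the restriction of $\theta(\cdot,h;\psi_\phi)$ to $[G^1]$ is an $(N-1)$-form on $S_\Gamma$. Let $c(h,\phi)\in\cH$ be its harmonic projection.

Expand $\theta(\cdot,h;\psi_\phi)$ by Proposition \ref{prop:rallis}(2). The expansion converges uniformly, since $[G]$ is compact. By Lemmas \ref{lem:VZ} and \ref{lem:rigid}, only the constants and the $\Theta(\sigma)$ with $\sigma\subset\cA_N(M_2(F))$ contribute to $c(h,\phi)$. Thus
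\[
c(h,\phi)\in\cI\oplus\cH_{M_2(F)}.
\]
The centre $\R_{>0}$ acts trivially on these representations, so integration along the circle only multiplies the harmonic projection by a constant. Hence $[E_\phi(\tau)]$ is a non-zero multiple of $c(h_\tau,\phi)$, where $h_\tau\in\SL_2(\R)^d$ carries $(i,\dots,i)$ to $\tau$. Proposition \ref{prop:series} and Lemma \ref{lem:orth} now give $\cZ\subset\cH_{M_2(F)}$.

Conversely, for $h\in\U(W)(\A_f)$ we have $c(h,\phi)=c(1,\omega(h)\phi)\in\cZ(\Gamma)$. By real approximation, $\U(W)(\A_f)$ has dense image in $[\U(W)]$. So $c(h,\phi)$ lies in the finite-dimensional space $\cZ(\Gamma)$ for all $h$. Integrate against $\bar f$, for $f\in\sigma\subset\cA_N(M_2(F))$. We find that the class of the harmonic form $\theta(\psi_\phi,f)$ lies in $\cZ$.

Choose the archimedean component of $f$ as in Lemma \ref{lem:arch} at $v_0$, and of lowest weight at the other real places. By Proposition \ref{prop:rallis}(1), this class is a fixed non-zero multiple of the image of $\phi\otimes\bar f_f$ in $\theta(\sigma_f)$. These images span $\theta(\sigma_f)$, so $\cH_{M_2(F)}\subset\cZ$.\qed

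\subsection{Maximal lattices}\label{sec:maximal}

\begin{lem}\label{lem:maximal}
Let $v$ be a finite non-split place at which $W_v$ is anisotropic. Then $\omega_v$ has no non-zero vector fixed by the stabilizer of $L_v$ in $G^1(F_v)$.
\end{lem}

\begin{proof}
The maximal lattice $L_v$ has an orthogonal summand with a basis of two isotropic vectors $e,e'$, where $(e,e')$ generates the inverse different \cite[\S4]{Shi}. We can choose this generator of trace zero. The stabilizer of $L_v$ then contains the group $\SL_2(\cO_{F_v})$ acting on this basis.

The restriction of $\omega_v$ to $\SL_2(F_v)$ is a multiple of the Weil representation of an anisotropic quaternary form. We may take this form to be the norm form of the quaternion division algebra, and the additive character to be unramified. A fixed function is supported in the maximal order, and so is its Fourier transform. It is therefore invariant under translation by the dual lattice. The dual lattice is strictly larger than the maximal order, so the function vanishes.
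\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
An algebra $B\in\fB$ can ramify only at finite places that are non-split in $E$. If $\cH_B$ has non-zero vectors of level $\Gamma(\fn)$, these places divide $\fn$ by Lemma \ref{lem:maximal}. Their number is even, so under the hypothesis of (1) we get $B=M_2(F)$. Theorems \ref{thm:A} and \ref{thm:B} now give (1).

For (2), take $B$ ramified at two non-split primes. Then $\cH_B$ is infinite-dimensional and meets $\cI\oplus\cZ$ trivially.
\end{proof}

\section{The unramified case}\label{sec:unr}

We keep the hypotheses of Theorem \ref{thm:C}, and $W$ is the split plane. Write $\overline{\Gamma(\fn)}=\prod K_v$. At an inert place, let $K_v'\subset\U(W_v)$ be the hyperspecial subgroup that fixes $\one_{L_v}$. At a split place, let $K'_v$ be the principal congruence subgroup of level $\fn$ in $\GL_2(\cO_{F_v})$. We set
\[
\cS_N(\fn)=\bigoplus_{\sigma\subset\cA_N(M_2(F))}\ \bigotimes_{v<\infty}\sigma_v^{K'_v}.
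\]

\begin{prop}\label{prop:dim}
For every finite place $v$,
\[
\dim\theta(\sigma_v)^{K_v}=\lvert\mathrm{Gr}_{2,N}(\cO_{F_v}/\fn)\rvert\cdot\dim\sigma_v^{K'_v},
\]
where the first factor is $1$ if $v\nmid\fn$.
\end{prop}

\begin{proof}
If $v$ splits, then $\theta(\sigma_v)=\bar\sigma_v\times\one$. The orbits of $K_v$ on $\mathrm{Gr}_{2,N}(F_v)$ are the points modulo $\fn$. The stabilizer of the standard plane in $K_v$ projects onto $K'_v$. So each orbit contributes a copy of $\bar\sigma_v^{K_v'}$.

If $v$ is inert, then $K_v$ is transitive on the primitive vectors of $L_v$ of any given length. Hence $\cS(V_v)^{K_v}$ is spanned by products of the functions $\one_{\varpi^kL_v}$ with additive characters of $Q(x)$. These are multiples of translates of $\one_{L_v}$ under $\U(W_v)$. So $\theta(\sigma_v)^{K_v}$ is the image of $\one_{L_v}\otimes\bar\sigma_v^{K'_v}$, a space of dimension at most one. If $\sigma_v$ is spherical, the value of \eqref{eq:form} on this vector is a quotient of local $L$-factors \cite[Theorem 3.1]{Li2}. These factors are finite since $\sigma_v$ is unitary and $N\geq5$. So the value is non-zero.
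\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Corollary \ref{cor:hodge}(1) and Theorem \ref{thm:B}, the cohomology in degree $N-1$ is the sum of $\cI$ and the spaces $\bigotimes_v\theta(\sigma_v)^{K_v}$, for $\sigma\subset\cA_N(M_2(F))$. The formula follows from Proposition \ref{prop:dim}.
\end{proof}

\begin{thebibliography}{BMM2}

\bibitem[AB]{AB} A. Ash and A. Borel, \emph{Generalized modular symbols}, Lecture Notes in Math. 1447, Springer, 1990.

\bibitem[Ba]{Ba} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).

\bibitem[BMM1]{BMM1} N. Bergeron, J. Millson and C. M{\oe}glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).

\bibitem[BMM2]{BMM2} N. Bergeron, J. Millson and C. M{\oe}glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

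\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Br]{Br} R. Branchereau, \emph{Eisenstein classes and generating series of modular symbols in $\SL_N$}, arXiv:2411.08690.

\bibitem[Cl]{Cl} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{On the automorphic theta representation for simply laced groups}, Israel J. Math. 100 (1997).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Ho]{Ho} R. Howe, \emph{Automorphic forms of low rank}, Lecture Notes in Math. 880, Springer, 1981.

\bibitem[Ja]{Ja} H. Jacquet, \emph{Principal $L$-functions of the linear group}, Proc. Sympos. Pure Math. 33, part 2, 1979.

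\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[JW]{JW} D. Jiang and C. Wu, \emph{On $(\chi,b)$-factors of cuspidal automorphic representations of unitary groups I}, J. Number Theory 161 (2016); arXiv:1409.0767. See also C. Wu, arXiv:2104.11954.

\bibitem[Ka]{Ka} M. Karel, \emph{Functional equations of Whittaker functions on $p$-adic groups}, Amer. J. Math. 101 (1979).

\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

\bibitem[La]{La} E. Lapid, \emph{A remark on Eisenstein series}, Progr. Math. 258, Birkh\"auser, 2008.

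\bibitem[Li1]{Li1} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).

\bibitem[Li2]{Li2} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On Selberg's eigenvalue conjecture}, Geom. Funct. Anal. 5 (1995).

\bibitem[Moe]{Moe} C. M{\oe}glin, \emph{Non nullit\'e de certains rel\`evements par s\'eries th\^eta}, J. Lie Theory 7 (1997).

\bibitem[PSR]{PSR} I. Piatetski-Shapiro and S. Rallis, \emph{$L$-functions for the classical groups}, Lecture Notes in Math. 1254, Springer, 1987.

\bibitem[Ro]{Ro} D. Rohrlich, \emph{Nonvanishing of $L$-functions for $\GL(2)$}, Invent. Math. 97 (1989).

\bibitem[Sa]{Sa} R. Salem, \emph{Algebraic numbers and Fourier analysis}, Heath, 1963.

\bibitem[Sc]{Sc} S. Schimpf, \emph{On the geometric construction of cohomology classes for cocompact discrete subgroups of $\SL_n(\R)$ and $\SL_n(\C)$}, Pacific J. Math. 282 (2016).

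\bibitem[Se]{Se} V. S\'echerre, \emph{Proof of the Tadi\'c conjecture (U0) on the unitary dual of $\GL_m(D)$}, J. Reine Angew. Math. 626 (2009).

\bibitem[Shim]{Shi} G. Shimura, \emph{Arithmetic of unitary groups}, Ann. of Math. 79 (1964).

\bibitem[Shin]{Shin} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).

\bibitem[Sp]{Sp} B. Speh, \emph{Unitary representations of $\GL(n,\R)$ with non-trivial $(\mathfrak g,K)$-cohomology}, Invent. Math. 71 (1983).

\bibitem[Vo]{Vo} D. Vogan, \emph{The unitary dual of $\GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[Wal]{Wal} N. Wallach, \emph{Lie algebra cohomology and holomorphic continuation of generalized Jacquet integrals}, Adv. Stud. Pure Math. 14, 1988.

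\bibitem[Wan]{Wan} S. Wang, \emph{Geometric cycles and bounded cohomology for a cocompact lattice in $\SL_n(\R)$}, arXiv:2010.08594.

\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).

\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\end{thebibliography}
\end{document}
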